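# The second-order term of optimal Riesz energy on spheres and manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the two-term expansion of the optimal Riesz $s$-energy of the sphere $S^d$ conjectured by Kuijlaars–Saff and Brauchart–Hardin–Saff, for every $d\ge2$ and $-2<s<d$, with a power-saving error. We also treat the logarithmic energy, the critical exponent $s=d$, and Green energies on closed manifolds. The constant does not depend on the manifold. Combined with known universal optimality theorems, our results give its value for $d=2,8,24$. This includes the $N^{3/2}$ term in Thomson's problem.

## 1. Introduction

Let $M\subset\mathbb R^n$ be a smooth compact connected submanifold of dimension $d\ge2$. Call $M$ *homogeneous* if a group of Euclidean isometries acts transitively on it. For an $N$-point set $X\subset M$, put
$$E_s(X)=\sum_{x\ne y}|x-y|^{-s},$$
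the sum being over ordered pairs. For $s=0$ use the kernel $-\log|x-y|$. Let $\mathcal E_s(M,N)$ be the infimum of $E_s$ if $s\ge0$, and the supremum if $s<0$. Let $I_s$ be the mean of the kernel over $M\times M$, continued meromorphically to $s>d$.

Brauchart, Hardin and Saff [BHS, Conjecture 3], extending [KS], conjectured that for $-2<s<d+2$, $s\ne0,d$,
$$\mathcal E_s(S^d,N)=I_sN^2+C_{s,d}\,|S^d|^{-s/d}N^{1+s/d}+o(N^{1+s/d}).\tag{1}$$
They made companion conjectures for $s=0$ and $s=d$, and predicted that the constants are Epstein zeta values when $d=2,4,8,24$.

### Previous results

- For $s>d$, (1) is a statement about the leading term only, and is proved in [HS].
- For $-2<s<d$, the second term was known up to constant factors, by work of Alexander, Stolarsky, Beck, Wagner, Rakhmanov–Saff–Zhou, Kuijlaars–Saff and Brauchart (see [BHS], and [BB] for explicit constants). Beltrán, Giannitsi, Hardin and Matzke [BGHM] recently extended these two-sided bounds to homogeneous $M$.
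- To my knowledge, the only case on a sphere with $s\le d$ where the limit was known to exist is the logarithmic energy on $S^2$ [BS]. Its value was obtained in [O2].
- In flat geometry, the limit is known for confined gases with $\max(0,d-2)\le s<d$ (see [PS1]) and for flat tori with $0\le s<d$ [HSSS].
- For $s=d=2$, Steinerberger [St] proved the conjectured upper bound.

### New results

We normalize $M$ to have volume one; the general case follows by dilation. Put $A_d=|S^{d-1}|$, and define $I^*$ by $I_z=A_d/(d-z)+I^*+o(1)$ as $z\to d$.

**Theorem A.** Let $d\ge2$ and $-2<s<d+1$. There are constants $C_{s,d}$ and $\varepsilon>0$, depending only on $s$ and $d$, such that every homogeneous $M$ of volume one satisfies
$$\begin{aligned}
\mathcal E_s(M,N)&=I_sN^2+C_{s,d}N^{1+s/d}+O(N^{1+s/d-\varepsilon})\qquad(s\ne0,d),\\
\mathcal E_0(M,N)&=I_0N^2-\tfrac1dN\log N+C_{0,d}N+O(N^{1-\varepsilon}),\\
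\mathcal E_d(M,N)&=\tfrac{A_d}{d}N^2\log N+(I^*+C_{d,d})N^2+O(N^{2-\varepsilon}).
\end{aligned}$$
For $s\ge d$, any $\varepsilon<1/(7d)$ is admissible.

Together with [HS], this proves (1) in its whole range. For $d<s<d+1/7$ the error is $o(N^2)$, so the analytically continued term $I_sN^2$ is detected as well.

Next let $M$ be any closed connected Riemannian manifold of dimension $d\ge2$ and volume one. Let $\varphi_m$ be real orthonormal Laplace eigenfunctions with eigenvalues $\lambda_m^2$, and let
$$g_\beta(x,y)=\sum_{m\ge1}\lambda_m^{-\beta}\varphi_m(x)\varphi_m(y)$$
be the kernel of $\Delta^{-\beta/2}$.

**Theorem B.** Let $-2<s<d$, $s\neq0$, and $\beta=d-s$. With the same $C_{s,d}$ and some $\varepsilon>0$,
$$\inf_{|X|=N}\sum_{x,y\in X}g_\beta(x,y)=\frac{\Gamma(s/2)\,C_{s,d}}{\pi^{d/2}2^\beta\Gamma(\beta/2)}N^{1+s/d}+O(N^{1+s/d-\varepsilon}),$$
where the terms $x=y$ are omitted if $s>0$.

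For $\beta=2$ and $d\ge3$ this is the Green energy. For $s<0$ the sum equals $\sum_{m\ge1}\lambda_m^{-\beta}|\sum_{x\in X}\varphi_m(x)|^2$. The Cassels–Montgomery inequality of [BGG] bounds this below by $cN^{1+s/d}$, and Theorem B gives the sharp constant.

Call a lattice $\Lambda$ of covolume one *universally optimal* if, for every $t>0$, it minimizes the energy per point for the potential $e^{-tr^2}$ among periodic configurations of density one. The $E_8$ and Leech lattices are universally optimal [CKMRV]. So is the triangular lattice, by the recent preprint [O1].

**Theorem C.** Suppose $\Lambda\subset\mathbb R^d$ is universally optimal, and let $\zeta_\Lambda(z)$ be the continuation of $\sum_{p\in\Lambda\setminus0}|p|^{-z}$. Then
$$C_{s,d}=\zeta_\Lambda(s)\ \ (s\ne0,d),\qquad C_{0,d}=\zeta_\Lambda'(0),\qquad C_{d,d}=\lim_{z\to d}\Big(\zeta_\Lambda(z)-\frac{A_d}{z-d}\Big).$$

On the unit sphere $S^2$, the coefficient of $N^{1+s/2}$ for $s\neq 0,2$ is therefore $6(\sqrt3/8\pi)^{s/2}\zeta(s/2)L(s/2,\chi_{-3})$. In particular,
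$$\begin{aligned}
\mathcal E_1(S^2,N)&=N^2-1.1061\ldots N^{3/2}+O(N^{3/2-\varepsilon}),\\
\mathcal E_{-1}(S^2,N)&=\tfrac43N^2-0.7985\ldots N^{1/2}+O(N^{1/2-\varepsilon}),\\
\mathcal E_2(S^2,N)&=\tfrac14N^2\log N-0.08576\ldots N^2+O(N^{2-\varepsilon}).
\end{aligned}$$
By Stolarsky's identity, the optimal $L^2$ spherical cap discrepancy on $S^2$ is asymptotic to $0.4467\ldots N^{-3/4}$, as conjectured in [Br].

Only the values for $d=2$ depend on [O1]. We do not prove the conjectured value for $d=4$; it would follow from universal optimality of $D_4$.

### Method

The lower bound develops the idea of Brandolini, Gariboldi and Gigante [BGG]. They use a kernel that is spectrally nonnegative and that, at scale $N^{-1/d}$, equals a nonnegative Euclidean radial kernel plus an error. They absorb the error using the sum of squared occupation numbers of small cells. We do this with Gaussians, as in [BDS]. Where [BGG] discard the interactions between different cells, we keep them and read them as the energy of a flat periodic configuration.

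For the upper bound, we remove the low frequencies from a nearly optimal periodic configuration and paste independent mean-zero pieces of it onto $M$. A thin reservoir of continuous mass keeps the result positive. We then round this measure to exactly $N$ points.

The Gaussian splitting is Ewald's, as in [HSSS, PS2]. Randomly translated periodic configurations are the "floating crystals" of [LLS]. The rounding combines jittered sampling with the pivotal method [DT]. The Yukawa cutoff in Section 6 is in the spirit of [CLY].

## 2. Setup

Let $R=N^{1/d}$ be large. Let $M_N$ be $M$ dilated by $R$, so that it has volume $N$. Write $\rho$ for its geodesic distance and $dx$ for its volume measure. Finite sets are identified with their counting measures. Constants $c,C$ depend only on $M$ and $s$. In Sections 2–5, $-2<s<d$ and $\beta=d-s$.

### Kernels

For Theorem A, let $G_t(x,y)=e^{-t|x-y|^2}$. For Theorem B, let $G_t=(\pi/t)^{d/2}p_{1/4t}$, where $p$ is the heat kernel of $M_N$. In both cases $G_t$ is nonnegative and positive definite, and $a_N(t)=\int G_t(x,y)\,dy$ does not depend on $x$. Moreover,
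$$|G_t-e^{-t\rho^2}|\le C(tR^2)^{-1/2}e^{-ct\rho^2}\qquad(tR^2\ge1),\tag{2}$$
$$0\le D_t(x,y):=\tfrac12\big(G_t(x,x)+G_t(y,y)\big)-G_t(x,y)\le Ct\rho^2\qquad(t>0).\tag{3}$$

By scaling, it suffices to check these for $R=1$. In the first case they follow from $c\rho\le|x-y|\le\rho$ and $\rho^2-|x-y|^2\le C\rho^4$. In the second case, (2) is the geometric mean of the parametrix bound $|G_t-e^{-t\rho^2}|\le C/t$ and the bound $Ce^{-ct\rho^2}$ given by the Gaussian upper estimate [Ch, LY]. Inequality (3) follows from $\sum_m e^{-v\lambda_m^2}|\nabla\varphi_m|^2\le Cv^{-d/2-1}$ for $v>0$ (see [BBG]).

By (2), $a_N(t)=(\pi/t)^{d/2}\big(1+O((tR^2)^{-1/2})\big)$ for $tR^2\ge1$. Define
$$u(r)=\int_1^\infty t^{s/2-1}e^{-tr^2}dt,\qquad \psi(r)=\int_0^1t^{s/2-1}(1-e^{-tr^2})\,dt,$$
$$u_N=\int_1^\infty t^{s/2-1}G_t\,dt,\qquad \psi_N=\int_0^1t^{s/2-1}D_t\,dt.$$
The function $u(|x|)$ is integrable on $\mathbb R^d$ and has Gaussian decay. For fixed $c>0$ it satisfies $u(cr)\le Cu(r)$ when $r\le1$. The function $\psi$ is Lipschitz in $r^2$.

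Fix $\sigma$ with $\max(0,-s)<\sigma<2$, and put $\kappa=\min(1/3,(s+2)/4)$. Then
$$|u_N-u(\rho)|\le CR^{-1}\big(u(\rho)+e^{-c\rho^2}\big),\tag{4}$$
$$0\le\psi_N\le C\rho^\sigma,\qquad|\psi_N-\psi(\rho)|\le C(1+\rho^2)R^{-\kappa}.\tag{5}$$
Indeed, (4) follows by integrating (2). For (5), integrate the bounds $D_t\le C\min(1,t\rho^2)$ and
$$|D_t-1+e^{-t\rho^2}|\le C\min\big(t\rho^2,(tR^2)^{-1/2}\big)\le C(t\rho^2)^{1-\kappa}(tR^2)^{-\kappa/2}.$$

For a positive measure $\mu$ and a signed measure $\nu$ of total mass zero, put
$$U_N(\mu)=\iint_{x\ne y}u_N\,d\mu\,d\mu,\qquad V_N(\nu)=-\iint\psi_N\,d\nu\,d\nu=\int_0^1t^{s/2-1}\iint G_t\,d\nu\,d\nu\,dt.$$
Both are nonnegative. If $\mu$ has mass $N$, define
$$\mathcal F_N(\mu)=U_N(\mu)+V_N(\mu-dx).$$
For an $N$-point set $X$, write
$$Q_t=\iint G_t\,d(X-dx)\,d(X-dx)=\sum_{x,y\in X}G_t(x,y)-Na_N(t)\ge0.\tag{6}$$

### The flat problem

Let $P\subset\mathbb R^d$ be a periodic set of density one. Let $e_h(P)$ be the average of $\sum_{p'\ne p}h(|p-p'|)$ over the points $p$ of one period, and put $m(h)=\inf_Pe_h(P)$.

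Expand $P=\sum_kc_ke^{ik\cdot x}$, so that $c_0=1$ and $|c_k|\le1$. Poisson summation gives
$$\operatorname*{avg}_p\sum_{p'\in P}e^{-t|p-p'|^2}e^{i\xi\cdot(p-p')}=(\pi/t)^{d/2}\sum_k|c_k|^2e^{-|k-\xi|^2/4t}.\tag{7}$$
For $0\le\tau\le1$, define
$$W_\tau(\xi)=\pi^{d/2}\int_\tau^1t^{-\beta/2-1}e^{-|\xi|^2/4t}dt,\qquad F_\tau(P)=e_u(P)+\sum_{k\ne0}W_\tau(k)|c_k|^2.$$
For $\tau>0$, let $f_\tau=\inf_PF_\tau(P)$. As $\tau\downarrow0$, $f_\tau$ increases to a limit $f\le F_0(\mathbb Z^d)<\infty$. By (7),
$$F_\tau(P)=e_{h_\tau}(P)-\Xi(\tau),\tag{8}$$
where
$$h_\tau(r)=\int_\tau^\infty t^{s/2-1}e^{-tr^2}dt,\qquad \Xi(\tau)=\int_\tau^1t^{s/2-1}\big((\pi/t)^{d/2}-1\big)dt.$$

Our main task is to prove that
$$\inf_{|X|=N}\mathcal F_N(X)=fN+O(N^{1-\varepsilon}).\tag{9}$$

## 3. The lower bound

For a finite set $X\subset M_N$, let $S$ be the number of pairs in $X^2$, diagonal included, at distance at most 1.

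**Lemma 1.** For $r\ge1$, at most $Cr^dS$ pairs are at distance at most $r$. The same bound holds per period for periodic sets in $\mathbb R^d$. If $\Omega^+$ is the 1-neighbourhood of $\Omega\subset M_N$, then $|X\cap\Omega|^2\le CS\operatorname{vol}(\Omega^+)$.

*Proof.* Partition $M_N$ into cells $B$ of diameter at most 1 and volume at least $c$. Their occupation numbers satisfy $\sum n_B^2\le S$. Each cell is within distance $r$ of at most $Cr^d$ cells, and $2n_Bn_{B'}\le n_B^2+n_{B'}^2$. This gives the first claim. For periodic sets, apply the same argument in large balls. The last claim is Cauchy–Schwarz. ∎

From now on,
$$\eta=R^{-1/3},\qquad\theta=1+R^{-1/7}.$$

**Lemma 2.** Let $1\le\ell\le R^{1/2}$. There are smooth embeddings $\Phi_1,\dots,\Phi_J:[0,\ell]^d\to M_N$ whose images have disjoint interiors, which distort distances by factors $1+O(\eta)$, and with $J\ell^d=N(1+O(\eta))$.

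*Proof.* Take a maximal $r$-separated set, with $r=R^{5/6}$. Normal coordinates at one of its points $z$ distort distances on $B(z,5r)$ by $1+O(r^2/R^2)=1+O(\eta)$. In these coordinates, keep the grid cubes of side $\ell$ that lie in the open Voronoi cell of $z$.

An uncovered point $x$ of this cell satisfies $|\rho(x,z)^2-\rho(x,z')^2|\le Cr\ell$ for one of boundedly many neighbours $z'$. In coordinates, $x$ thus lies in one of boundedly many slabs of width $C(\ell+\eta r)\le C\eta r$. The cell lies between $B(z,r/2)$ and $B(z,r)$, so the uncovered proportion is $O(\eta)$. ∎

**Lemma 3.** Let $h\ge0$ be nonincreasing, with $h(r)\le\exp(-r/(2R^{1/7}))$ for $r\ge R^{1/6}$. Let $|X|=N$ and $S\le N\log^2R$. For large $N$, uniformly in $h$ and $X$,
$$m\big(h(\theta\,\cdot)\big)\le\frac\theta N\sum_{x\ne y}h(\rho(x,y))+\frac1R.$$

*Proof.* Apply Lemma 2 with $\ell=R^{1/2}$. Keep only the points of $X$ that lie in the sets $\Phi_j([R^{1/6},\ell-R^{1/6}]^d)$. By Lemma 1, this discards $O(NR^{-1/6}\log R)$ points.

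Pull the remaining points back, place the $J$ cubes in a row, and repeat this box periodically. A dilation by $1+O(R^{-1/6}\log R)$ produces a configuration $P$ of density one, with at least $N/\theta$ points per period.

If $p,p'$ lie in the same cube and come from $x,y$, then $\theta|p-p'|\ge\rho(x,y)$. Points in different cubes are at distance at least $R^{1/6}$. By Lemma 1 and the decay of $h$, such pairs contribute at most $1/R$ per point. ∎

**Proposition 4.** If $R^{-1/7}\le\tau\le1$ and $|X|=N$, then
$$\mathcal F_N(X)/N\ge f_\tau-C\tau^{-(\beta+1)/2}R^{-1/7}.$$

*Proof.* We may assume $\mathcal F_N(X)\le fN$. By (4), $u_N\ge c$ where $\rho\le1$, so $S\le CN$. Then (4) and Lemma 1 give
$$U_N(X)\ge\sum_{x\ne y}u(\rho)-CN/R.$$

Put $\tau'=\tau/\theta^2$. For $t<\tau'$ use $Q_t\ge0$. For $\tau'\le t\le1$, (2) and Lemma 1 give
$$Q_t=\sum_{x\ne y}e^{-t\rho^2}+N-N(\pi/t)^{d/2}+O\big(NR^{-1}t^{-(d+1)/2}\big).$$
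Integrating, we obtain
$$\frac{\mathcal F_N(X)}N\ge\frac1N\sum_{x\ne y}h_{\tau'}(\rho)-\Xi(\tau')-C\tau^{-(\beta+1)/2}R^{-1}.$$
Apply Lemma 3 to $h_{\tau'}$, noting that $h_{\tau'}(\theta r)=\theta^{-s}h_\tau(r)$. The claim follows from (8), since $m(h_\tau)\le C\tau^{-\beta/2}$ and $|\Xi(\tau')-\Xi(\tau)|\le C\tau^{-\beta/2}R^{-1/7}$. ∎

## 4. The upper bound

For small $\delta>0$, set
$$K=\delta^{(3d+3)/\beta},\qquad\tau=K^4,\qquad w=\delta^{-2}K^{-1},\qquad\ell=w/\delta.$$
Note that $K\le\delta$. A quantity is *negligible* if it is $O_j(\delta^j)$ for every $j$.

### A random patch

**Lemma 5.** There is a constant $C_1$ such that, for small $\delta$, there is a random signed measure $\tilde\omega=\alpha-b(x)\,dx$ supported in $[w,\ell-w]^d$ with the following properties. Its total mass is always zero, $\mathbb E\tilde\omega=0$, and $\alpha$ is a finite sum of atoms with weights in $(0,1]$. Moreover:

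1. $-2\le b\le1+C_1\delta$, and $b\ge\mathbb Eb-4\delta$ everywhere whenever $\alpha\ne0$.
2. The expected number of atoms of weight one is at least $(1-C\delta)\ell^d$.
3. With $\lambda=1+(C_1+2)\delta$ and $V(\nu)=-\iint\psi(\lambda|x-y|)\,d\nu\,d\nu$,
$$\mathbb E\Big[\iint_{x\ne y}u(|x-y|)\,d\alpha\,d\alpha+V(\tilde\omega)\Big]\le(f_\tau+C\delta)\ell^d.$$

*Proof.* Choose $P$ with $F_\tau(P)\le f_\tau+\delta$. No constant below depends on $P$ or on its period.

*Step 1: spectral bounds.* Since $e^{-2r^2}\le Cu(r)$, identity (7) with $t=2$ gives
$$\sum_{|k-\xi|\le1}|c_k|^2\le C\qquad\text{for all }\xi.\tag{10}$$
For $|k|\le1$ we have $W_\tau(k)\ge c\max(|k|,K)^{-\beta}$. Writing $\widetilde W(\xi)=|\xi|^{-\beta}e^{-|\xi|^2/16}$, we deduce
$$\sum_{0<|k|<K}|c_k|^2\le CK^\beta,\qquad\sum_{|k|\ge K}\widetilde W(k)|c_k|^2\le C.\tag{11}$$

*Step 2: construction.* Take a smooth function $0\le\chi\le1$, supported in $[w,\ell-w]^d$ and equal to 1 on $[2w,\ell-2w]^d$, with $|\nabla^j\chi|\le C_jw^{-j}$. Let $v$ be uniform in a period cell of $P$. Put
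$$P_v=\sum_{p\in P}\delta_{p-v},\qquad g(x)=\sum_{0<|k|<K}c_ke^{ik\cdot(x+v)},\qquad\omega=\chi\cdot\big(P_v-(1+g+q)\,dx\big).$$
Here the random constant $q$ is chosen so that $\omega$ has mass zero. With the convention $\hat\chi(\xi)=\int\chi e^{-i\xi\cdot x}dx$, we have
$$q=\sum_{|k|\ge K}c_ke^{ik\cdot v}\frac{\hat\chi(-k)}{\hat\chi(0)},\qquad\hat\omega(\xi)=\sum_{|k|\ge K}c_ke^{ik\cdot v}B_k(\xi),$$
where
$$B_k(\xi)=\hat\chi(\xi-k)-\hat\chi(-k)\hat\chi(\xi)/\hat\chi(0).$$

If $|\xi|\ge\delta K$, then $w|\xi|\ge\max(1/\delta,|\xi|)$. Since $\ell$ is a fixed power of $1/\delta$, integration by parts gives
$$|\hat\chi(\xi)|+|\nabla\hat\chi(\xi)|\le C_j\delta^j(1+|\xi|)^{-j}\qquad(|\xi|\ge\delta K,\ j\ge1).\tag{12}$$
By (10) and (12), $\mathbb Eq^2$ is negligible.

On a cube of side $1/K$, Sobolev's inequality gives $\sup g^2\le C\sum_{j\le d}K^{d-2j}\int|\nabla^jg|^2$. By (11), the right side has expectation at most $CK^\beta=C\delta^{3d+3}$. The cube $[0,\ell]^d$ is covered by $C\delta^{-3d}$ such cubes. Hence the event
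$$\mathcal G=\Big\{|q|\le\delta,\ \sup_{[0,\ell]^d}|g|\le\delta\Big\}$$
has probability at least $1-C\delta$.

Define
$$\tilde\omega=1_{\mathcal G}\omega-\mathbb E[1_{\mathcal G}\omega],\qquad\alpha=1_{\mathcal G}\chi P_v,\qquad b_0=1_{\mathcal G}\chi(1+g+q).$$
Since $\mathbb EP_v=dx$, we have $\mathbb E\alpha=b_1\,dx$ with $0\le b_1\le\chi$. Thus $b=b_1+b_0-\mathbb Eb_0$. On $\mathcal G$ we have $|b_0-\chi|\le2\delta\chi$, and therefore
$$(1-C\delta)\chi\le\mathbb Eb_0\le(1+2\delta)\chi.$$
This proves property 1, with $C_1$ independent of $\lambda$.

The expected mass of $\alpha$ is $\int\mathbb Eb_0\ge(1-C\delta)\ell^d$. Its expected mass outside $[2w,\ell-2w]^d$ is at most $C\delta\ell^d$. This proves property 2.

*Step 3: energy.* The expected $u$-energy of $\alpha$ is at most $\ell^de_u(P)$. For measures of mass zero,
$$V(\nu)=(2\pi)^{-d}\int W^*|\hat\nu|^2,\qquad W^*(\xi)=\lambda^{-d}W_0(\xi/\lambda)\le C\widetilde W(\xi).$$
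So $V$ is a nonnegative quadratic form. Using Parseval's identity in $v$,
$$\mathbb EV(\tilde\omega)\le\mathbb EV(1_{\mathcal G}\omega)\le\mathbb EV(\omega)=\sum_{|k|\ge K}|c_k|^2(2\pi)^{-d}\int W^*|B_k|^2.\tag{13}$$

Fix $k$ with $|k|\ge K$. On $|\xi|\le K/2$, the identity $B_k(0)=0$ and (12) give $|B_k(\xi)|\le C_j\delta^j(1+|k|)^{-j}|\xi|$. The function $|\xi|^{2-\beta}$ is locally integrable, because $s>-2$.

On $|\xi|>K/2$, we have $W^*\le CK^{-\beta}e^{-|\xi|^2/16}$. By (12), we may there replace $B_k(\xi)$ by $\hat\chi(\xi-k)$, and then restrict to $|\xi-k|\le\delta K$.

The total error in these steps is a negligible multiple of $(1+|k|)^{-d-1}$. By (10), its contribution to (13) is negligible.

Now let $|\xi-k|\le\delta K$, and put $y=|k|^2/4t$. Then
$$e^{-|\xi|^2/(4\lambda^2t)}\le e^{-(1-C\delta)y}\le e^{-y}+C\delta e^{-y/2}.$$
If $t\le\tau$, then $y\ge K^{-2}/4$, so $e^{-y}\le\delta e^{-y/2}$. Integrating in $t$ yields
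$$W^*(\xi)\le W_\tau(k)+C\delta\widetilde W(k).$$
Since $(2\pi)^{-d}\int|\hat\chi|^2\le\ell^d$, (11) and (13) give
$$\mathbb EV(\tilde\omega)\le\ell^d\Big(\sum_{k\ne0}W_\tau(k)|c_k|^2+C\delta\Big).$$
This proves property 3. ∎

### Rounding

**Lemma 6.** Let $\mu=\mu_a+\phi\,dx$ have mass $N$ on $M_N$, where $\phi\ge\delta\ge1/R$ and $\mu_a$ is a finite sum of atoms with weights in $(0,1]$. Let $n_1$ be the number of atoms of weight one. Then some $N$-point set $X$ satisfies
$$\mathcal F_N(X)\le\mathcal F_N(\mu)+C\delta^{-\sigma/d}(N-n_1).$$

*Proof.* Let $\nu$ be a positive measure of integer mass $n$ with finitely many atoms, all of weight at most one. We first show that there is a random $n$-point set $Z$ with
$$\mathbb EZ=\nu,\qquad\nu^{(2)}:=\mathbb E\sum_{z\ne z'}\delta_{(z,z')}\le\nu\otimes\nu.\tag{14}$$

If at most one atom has fractional weight, split $\nu$ into $n$ probability measures without dividing any atom, and sample from them independently.

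Otherwise, take two fractional atoms at $x,y$, with weights $a,a'$. Add $\xi(\delta_x-\delta_y)$ to $\nu$, where $\xi$ has mean zero and takes the two values $\min(1-a,a')$ and $-\min(a,1-a')$. This preserves the mean and lowers the number of fractional atoms. It does not increase the expected product measure off the diagonal. Induction proves (14).

Now let $\mu'$ be $\mu$ with its unit atoms removed. Partition $M_N$ into Voronoi cells of volume at least $1/\delta$ and diameter at most $D=C\delta^{-1/d}$. Each cell carries continuous mass at least one. Choose a rooted spanning tree of the adjacency graph of the cells.

Working from the leaves, let each cell pass to its parent less than one unit of its own continuous mass, so that the total mass it retains is an integer. The root then also has integer mass. This writes $\mu'=\sum_i\nu_i$, where each $\nu_i$ has integer mass $|\nu_i|$ and support of diameter at most $3D$. No atom has been divided.

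Take independent sets $Z_i$ as in (14), and let $X$ be their union together with the unit atoms. Almost surely $X$ has $N$ distinct points. By (14), $\mathbb EU_N(X)\le U_N(\mu)$. By independence, and because $\psi_N(x,x)=0$,
$$\mathbb EV_N(X-dx)=V_N(\mu-dx)+\sum_i\iint\psi_N\,d\big(\nu_i\otimes\nu_i-\nu_i^{(2)}\big).$$
The $i$-th measure in this sum is positive, with mass $|\nu_i|^2-|\nu_i|(|\nu_i|-1)=|\nu_i|$. By (5), the sum is at most $CD^\sigma(N-n_1)$. ∎

### Pasting

**Proposition 7.** If $\delta$ is small and $R\ge\ell^{(d+3)/\kappa}$, then
$$\inf_{|X|=N}\mathcal F_N(X)/N\le f_\tau+C\delta^{1-\sigma/d}.$$

*Proof.* Apply Lemma 2 with side $\lambda\ell$, and put $\Psi_j(x)=\Phi_j(\lambda x)$. Since $\eta\le\delta^2$, these maps increase distances and have Jacobian at least $\lambda$. Also $(1-C\delta)N\le J\ell^d\le N$.

Take independent copies $\tilde\omega_j$ of the patch, and set
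$$\mu=dx+\sum_j\Psi_{j*}\tilde\omega_j=\mu_a+\phi\,dx.$$
This measure has mass $N$ and mean $dx$. Property 1 and the choice of $\lambda$ give $\delta\le\phi\le3$. In particular $\mathbb E\mu_a\le dx$. Property 2 gives
$$\mathbb E\int\phi\le\mathbb E(N-n_1)\le C\delta N.\tag{15}$$

The patches are independent with mean zero, so the cross terms in $\mathbb EV_N(\mu-dx)$ vanish. Each patch has total variation at most $C\ell^d$. By (5) and Lemma 2,
$$\mathbb EV_N(\mu-dx)\le J\big(\mathbb EV(\tilde\omega)+C\ell^{2d+2}R^{-\kappa}\big)\le J\,\mathbb EV(\tilde\omega)+C\delta N.$$

We split $\mathbb EU_N(\mu)$ into four parts, using $\sup_x\int u_N(x,y)\,dy\le C$.

- *Two atoms in one patch.* By (4), these contribute at most $J\,\mathbb E\iint_{x\ne y}u\,d\alpha\,d\alpha+CJ\ell^{2d}/R$.
- *Atoms in different patches.* These are independent, have intensity at most one, and lie at distance at least $w$. They contribute a negligible multiple of $N$.
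- *An atom of patch $j$ against $\phi(y)$.* If $y$ is outside that patch, then $\phi(y)$ is independent of the patch. If $y$ is inside, then $\phi(y)\le\mathbb E\phi(y)+4\delta$ by property 1. The contribution is at most $C\int(\mathbb E\phi+4\delta)\le C\delta N$.
- *The continuous part against itself.* This is at most $C\,\mathbb E\int\phi\le C\delta N$.

By property 3, $\mathbb E\mathcal F_N(\mu)\le(f_\tau+C\delta)N$. Lemma 6 and (15) finish the proof. ∎

*Proof of (9).* Since $\sigma<2\le d$, Propositions 4 and 7 provide $a,A>0$, depending only on $s$ and $d$, such that
$$\big|\inf_X\mathcal F_N(X)/N-f_\tau\big|\le C\tau^a\qquad\text{for small }\tau\text{ and }R\ge\tau^{-A}.$$
Comparing two values of $\tau$ at one large $N$ gives $|f-f_\tau|\le2C\tau^a$. Now take $\tau=R^{-1/A}$. ∎

## 5. Proof of the theorems for $s<d$

**Theorem A.** We use the identities
$$\Gamma(\tfrac s2)r^{-s}=\int_0^\infty t^{s/2-1}\big(e^{-tr^2}-1_{s<0}\big)dt,\qquad-2\log r=\int_0^\infty\big(e^{-tr^2}-e^{-t}\big)\frac{dt}t.$$
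Sum over distinct pairs of the dilated configuration in $M_N$, and subtract the integral over $M_N^2$. By (6), the resulting integrand against $t^{s/2-1}dt$ is

- $Q_t-N$ if $s>0$,
- $Q_t$ if $s<0$,
- $Q_t-N+Ne^{-t}$ if $s=0$.

Split the integral at $t=1$. With $\gamma$ denoting Euler's constant, this gives
$$\Gamma(\tfrac s2)R^{-s}\big(E_s(X)-I_sN^2\big)=\mathcal F_N(X)-N\Big(\frac2s+\frac{2\pi^{d/2}}\beta+O(R^{-1})\Big),\tag{16}$$
$$2\big(E_0(X)-I_0N^2+N\log R\big)=\mathcal F_N(X)-N\Big(\gamma+\frac{2\pi^{d/2}}d+O(R^{-1})\Big).$$
For $s<0$ we have $\Gamma(s/2)<0$, so minimizing $\mathcal F_N$ corresponds to maximizing $E_s$. Thus (9) proves Theorem A, with
$$C_{s,d}=\frac{f-2/s-2\pi^{d/2}/\beta}{\Gamma(s/2)},\qquad C_{0,d}=\frac12\Big(f-\gamma-\frac{2\pi^{d/2}}d\Big).\tag{17}$$

**Theorem B.** Put $\bar G_t=G_t-(\pi/t)^{d/2}/N$. The eigenfunction expansion gives
$$\pi^{d/2}2^\beta\Gamma(\beta/2)R^{-s}g_\beta=\int_0^\infty t^{s/2-1}\bar G_t\,dt.$$
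We have $\sum_{x,y\in X}\bar G_t=Q_t$. By (2) and the spectral gap, $|\bar G_t(x,x)-1|\le C\min(1,(tR^2)^{-1/2})$.

Sum over pairs, omitting the diagonal when $s>0$, and split at $t=1$. We obtain the right side of (16), with $O(R^{-1})$ replaced by $O(R^{-\varepsilon})$ for some $\varepsilon>0$. Apply (9).

**Theorem C.** By (8) and universal optimality, $f_\tau=F_\tau(\Lambda)$ for all $\tau>0$. Hence $f=F_0(\Lambda)$. The quantity $F_0(\Lambda)$ is entire in $s$, and Riemann's continuation formula, obtained from (7), reads
$$\Gamma(\tfrac s2)\zeta_\Lambda(s)=F_0(\Lambda)-\frac2s-\frac{2\pi^{d/2}}{d-s}.$$
Compare this with (17). For $s=0$, use that the left side equals $-2/s+\gamma+2\zeta_\Lambda'(0)+O(s)$. ∎

## 6. The range $d\le s<d+1$

Let $M$ be homogeneous, and let $\epsilon_N=N^{-1-s/d}\mathcal E_s(M,N)$. This is the minimal energy per point on $M_N$. Split $r^{-s}=Y_L(r)+H_L(r)$, where
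$$Y_L(r)=r^{-s}e^{-r/L},\qquad H_L(r)=r^{-s}(1-e^{-r/L}),$$
and put $T_N(L)=\int_{M_N}H_L(|x-y|)\,dy$.

For $2\le L\le R$, both $T_N(L)$ and $m(Y_L)\le e_{Y_L}(\mathbb Z^d)$ are $O(\log R)$. Also $\log H_L(r)$ is Lipschitz in $(\log r,\log L)$.

**Proposition 8.** For $2\le L\le R^{1/7}$,
$$\epsilon_N=m(Y_L)+T_N(L)+O\big(L^{-1}+R^{-1/7}\log R\big).$$

*Proof. Upper bound.* Choose $P$ with $e_{Y_L}(P)\le m(Y_L)+1/L$. Take an isotropic Poisson hyperplane tessellation of $\mathbb R^d$ in which two points at distance $r$ share a cell with probability $e^{-r/L}$. Fill each cell with an independent uniform translate of $P$.

The resulting process $\Pi$ has intensity one. For a cube $\Omega$ and $h\ge0$, separating pairs in the same cell from the others gives
$$\mathbb E\sum_{\substack{x,y\in\Pi\cap\Omega\\x\ne y}}h(|x-y|)\le|\Omega|\,e_{h(r)e^{-r/L}}(P)+\iint_{\Omega^2}h(|x-y|)\big(1-e^{-|x-y|/L}\big)dx\,dy.\tag{18}$$
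Taking $h=1$ and using Lemma 1, we get $\operatorname{Var}|\Pi\cap\Omega|\le C|\Omega|L^d\log R$.

Apply Lemma 2 with $\ell=R^{1/2}$, and let $\Omega=\theta[R^{1/6},\ell-R^{1/6}]^d$. Map independent copies of $\Pi\cap\Omega$ into $M_N$ by $x\mapsto\Phi_j(x/\theta)$. The total number of points has mean at least $\theta N$ and variance at most $CNL^d\log R$. By Chebyshev's inequality, it is at least $N$ with probability at least $1-1/R$. Deleting points lowers the energy, so the expected energy is at least $(1-1/R)N\epsilon_N$.

Within each cube, apply (18) with $h=r^{-s}$. Points in different cubes are independent and lie at distance $r\ge cR^{1/6}$, where $r^{-s}\le(1+1/R)H_L(r)$. Hence the expected energy is at most
$$(1+CR^{-1/7})\,N\big(e_{Y_L}(P)+T_N(L)\big).$$
This proves the upper bound. In particular, $\epsilon_N\le C\log R$.

*Lower bound.* A minimizer $X$ therefore has $S\le CN\log R$. Put $L'=\theta L$. Since $|x-y|\le\rho$ and $Y_{L'}(\theta r)=\theta^{-s}Y_L(r)$, Lemma 3 gives
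$$\frac1N\sum_{x\ne y}Y_{L'}(|x-y|)\ge m(Y_L)-CR^{-1/7}\log R.$$

The function $H_{L'}(r)=r^{1-s}\int_0^{1/L'}e^{-vr}dv$ is completely monotone in $r^2$. By Bernstein's theorem, it is a positive mixture of the Gaussians $e^{-tr^2}$. Let $H^0$ be the part of the mixture with $t\le1$. Then
$$H^0(0)\le eH_{L'}(1)\le e/L,$$
$$0\le H_{L'}(r)-H^0(r)\le e^{-r^2/2}H_{L'}(r/\sqrt2)\le CL^{-1}r^{1-s}e^{-r^2/2}.$$
The last function is integrable in dimension $d$, because $s<d+1$. Integrating (6) over the mixture gives
$$\frac1N\sum_{x\ne y}H_{L'}(|x-y|)\ge\int_{M_N}H^0(|x-y|)\,dy-H^0(0)\ge T_N(L')-C/L.$$
Finally, $T_N(L')=T_N(L)+O(R^{-1/7}\log R)$. ∎

**Completion of Theorem A.** On $M$, the distribution of $|x-y|$ has density $A_dr^{d-1}(1+O(r^2))$ near $r=0$. Subtracting the leading term continues $I_z$ to $\operatorname{Re}z<d+2$, with the pole stated in Section 1.

For $d<s<d+1$, combine this subtraction with
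$$\int_0^\infty r^{d-1-s}(1-e^{-r/L})\,dr=-\Gamma(d-s)L^{d-s}.$$
We obtain
$$T_N(L)=I_sR^{d-s}-A_d\Gamma(d-s)L^{d-s}+O(L^2/R^2).$$
The error is uniform as $s\downarrow d$. So for $s=d$,
$$T_N(L)=A_d\log R+I^*-A_d(\log L-\gamma)+O(L^2/R^2).$$

Define
$$\begin{aligned}
\Delta_N&=\epsilon_N-I_sR^{d-s},& c(L)&=m(Y_L)-A_d\Gamma(d-s)L^{d-s}&&(s>d),\\
\Delta_N&=\epsilon_N-A_d\log R-I^*,& c(L)&=m(Y_L)-A_d(\log L-\gamma)&&(s=d).
\end{aligned}$$
Proposition 8 says that $\Delta_N=c(L)+O(L^{-1}+R^{-1/7}\log R)$. Comparing two values of $L$ as $N\to\infty$ shows that $c(L)=C_{s,d}+O(1/L)$ for some constant $C_{s,d}$. This constant is independent of $M$, because $c(L)$ is. Taking $L=R^{1/7}$ gives
$$\Delta_N=C_{s,d}+O(R^{-1/7}\log R),$$
which is Theorem A in this range.

**Completion of Theorem C.** The function $Y_L$ is also a positive mixture of Gaussians. Hence $m(Y_L)=\sum_{p\in\Lambda\setminus0}Y_L(|p|)$. For $s>d$, this tends to $\zeta_\Lambda(s)$ as $L\to\infty$. For $s=d$, Mellin inversion and the residue at $z=0$ give
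$$m(Y_L)=\frac1{2\pi i}\int_{\operatorname{Re}z=1}\Gamma(z)L^z\zeta_\Lambda(d+z)\,dz=A_d(\log L-\gamma)+\lim_{z\to d}\Big(\zeta_\Lambda(z)-\frac{A_d}{z-d}\Big)+o(1).$$
This identifies $C_{d,d}$. ∎

## References

- [BB] D. Bilyk, J. S. Brauchart, *On the lower bounds for the spherical cap discrepancy*, arXiv:2502.15984.
- [BBG] P. Bérard, G. Besson, S. Gallot, *Embedding Riemannian manifolds by their heat kernel*, Geom. Funct. Anal. 4 (1994).
- [BDS] D. Bilyk, F. Dai, S. Steinerberger, *General and refined Montgomery lemmata*, arXiv:1801.07701.
- [BGG] L. Brandolini, B. Gariboldi, G. Gigante, *On a sharp lemma of Cassels and Montgomery on manifolds*, arXiv:2003.09339.
- [BGHM] C. Beltrán, C. Giannitsi, D. P. Hardin, R. W. Matzke, *Asymptotics for Riesz and logarithmic energy on compact submanifolds*, arXiv:2612.00172.
- [BHS] J. S. Brauchart, D. P. Hardin, E. B. Saff, *The next-order term for optimal Riesz and logarithmic energy asymptotics on the sphere*, Contemp. Math. 578 (2012).
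- [Br] J. S. Brauchart, *Optimal discrete Riesz energy and discrepancy*, arXiv:1103.3088.
- [BS] L. Bétermin, E. Sandier, *Renormalized energy and asymptotic expansion of optimal logarithmic energy on the sphere*, Constr. Approx. 47 (2018).
- [Ch] I. Chavel, *Eigenvalues in Riemannian Geometry*, Academic Press, 1984.
- [CKMRV] H. Cohn, A. Kumar, S. D. Miller, D. Radchenko, M. Viazovska, *Universal optimality of the $E_8$ and Leech lattices and interpolation formulas*, Ann. of Math. 196 (2022).
- [CLY] J. Conlon, E. H. Lieb, H.-T. Yau, *The $N^{7/5}$ law for charged bosons*, Comm. Math. Phys. 116 (1988).
- [DT] J.-C. Deville, Y. Tillé, *Unequal probability sampling without replacement through a splitting method*, Biometrika 85 (1998).
- [HS] D. P. Hardin, E. B. Saff, *Minimal Riesz energy point configurations for rectifiable $d$-dimensional manifolds*, Adv. Math. 193 (2005).
- [HSSS] D. P. Hardin, E. B. Saff, B. Z. Simanek, Y. Su, *Next order energy asymptotics for Riesz potentials on flat tori*, arXiv:1511.01552.
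- [KS] A. B. J. Kuijlaars, E. B. Saff, *Asymptotics for minimal discrete energy on the sphere*, Trans. Amer. Math. Soc. 350 (1998).
- [LLS] M. Lewin, E. H. Lieb, R. Seiringer, *Floating Wigner crystal with no boundary charge fluctuations*, Phys. Rev. B 100 (2019).
- [LY] P. Li, S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).
- [O1] OpenAI, *Universal optimality of the triangular lattice*, preprint, September 2026, github.com/openai/math.
- [O2] OpenAI, *Triangular minimality for planar Coulomb renormalized energy*, preprint, September 2026, github.com/openai/math.
- [PS1] M. Petrache, S. Serfaty, *Next order asymptotics and renormalized energy for Riesz interactions*, J. Inst. Math. Jussieu 16 (2017).
- [PS2] M. Petrache, S. Serfaty, *Crystallization for Coulomb and Riesz interactions as a consequence of the Cohn–Kumar conjecture*, Proc. Amer. Math. Soc. 148 (2020).
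- [St] S. Steinerberger, *A set of points on the sphere with small Riesz energy*, arXiv:2607.08049.
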